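\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage[nameinlink]{cleveref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}{Observation}
\newtheorem{definition}{Definition}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\old}{\mathrm{old}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\E}{\mathbb{E}}

\title{Constant-Time Dynamic Edge Coloring Down to Vizing's Bound,\\via Traceable Vizing Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a $(\Delta+1)$ edge coloring of a fully dynamic graph of maximum degree $\Delta$ can be maintained in $O(\Delta^6\log\Delta)$ expected amortized update time against an oblivious adversary, independently of the number of vertices. It follows that a $(1+\epsilon)\Delta$ edge coloring can be maintained in $\widetilde O(\epsilon^{-12})$ expected amortized time for every $\Delta\ge1/\epsilon$. This degree threshold is optimal. The constant-time algorithm of Ghaffari and Peng needs $\Delta\ge\widetilde\Theta(1/\epsilon^2)$.

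Their time bound holds in expectation for each single update. In this stronger sense, we maintain a $(\Delta+2)$ edge coloring in time $2^{\poly(\Delta)}$. This lowers their threshold to $2/\epsilon$, with update time $2^{\poly(1/\epsilon)}$ in the new range.

Our main observation is that a multi-step Vizing chain can be retraced from its first edge in the coloring that it produces. This allows one entropy-compression argument to cover the whole update sequence without ever naming a vertex.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper gives dynamic edge-coloring algorithms that use as few as $\Delta+1$ colors and whose update time does not depend on the size of the graph. We first recall the closest results and state ours, and then survey further work.

\subsection{Context and our contribution}

A simple graph on $n$ vertices starts with no edges and undergoes edge insertions and deletions. Its maximum degree never exceeds a known bound $\Delta$, and the adversary is oblivious: the updates do not depend on the algorithm's random choices. By Vizing's theorem~\cite{Viz}, $\Delta+1$ colors always suffice for a proper edge coloring. How close can one get to this bound with update time independent of $n$?

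Bhattacharya, Costa, Panski, and Solomon~\cite{BCPS} obtained $(1+\epsilon)\Delta$ colors in $\poly(1/\epsilon)$ time when $\Delta\ge(\log n)^{\poly(1/\epsilon)}$. Ghaffari and Peng~\cite[Theorem~1]{GP} recently proved that $\poly(1/\epsilon)$ worst-case expected update time is possible whenever
\[
\Delta\ge\Delta_\epsilon,\qquad\text{where }\Delta_\epsilon=\widetilde\Theta(1/\epsilon^2).
\]
Here \emph{worst-case expected} means that the expected time of each update is bounded. Their threshold comes from the sampling fluctuations of the nibble method, which needs about $\sqrt\Delta$ extra colors. For smaller palettes, the known bounds for general graphs grow with $n$, such as Christiansen's $\poly(\Delta,\log n)$ bound for $\Delta+1$ colors~\cite{Chr}.

\paragraph{Our main results.} We obtain constant amortized update time in the whole range of degrees.

\begin{theorem}\label{thm:main}
For every $0<\epsilon<1$ and every $\Delta\ge1/\epsilon$, a randomized dynamic algorithm maintains a proper edge coloring with at most $(1+\epsilon)\Delta$ colors in $O(\epsilon^{-12}\log^7(2/\epsilon))$ expected amortized update time against an oblivious adversary.
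\end{theorem}

The threshold cannot be lowered. If $\Delta<1/\epsilon$, only $\Delta$ colors are allowed, and for every $\Delta\ge2$ some graphs need more. The core of \Cref{thm:main} is a dynamic form of Vizing's theorem.

\begin{theorem}\label{thm:vizing}
A randomized dynamic algorithm maintains a proper $(\Delta+1)$ edge coloring with the following guarantee. For every fixed sequence of $T$ updates and every $s\ge0$, the total time is $O(\Delta^6(T\log(\Delta+1)+s))$ with probability at least $1-2^{-s}$. In particular, the expected amortized update time is $O(\Delta^6\log(\Delta+1))$.
\end{theorem}

With one more color, we can also bound the expected cost of each update, as in~\cite{GP}.

\begin{theorem}\label{thm:worst}
A randomized dynamic algorithm maintains a proper $(\Delta+2)$ edge coloring in $2^{\poly(\Delta)}$ worst-case expected update time against an oblivious adversary. Consequently, for every $0<\epsilon<1$ and every $\Delta\ge2/\epsilon$, a $(1+\epsilon)\Delta$ edge coloring can be maintained in $2^{\poly(1/\epsilon)}$ worst-case expected update time.
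\end{theorem}

Kaplan, Naori, and Sadeh~\cite{KNS} asked whether $\Delta+c$ colors can be maintained with recourse (the number of recolored edges per update) independent of $n$, and settled this for forests. For general graphs, our results give a positive answer for every $c\ge2$, and for $c=1$ in the amortized sense.

\paragraph{Our Method, and Technical Contributions.} We use alternating paths instead of the nibble. There are three ingredients.
\begin{enumerate}
\renewcommand{\labelenumi}{(\Roman{enumi})}
\item \textbf{Traceable Vizing chains.} We color a new edge with a variant of the randomized multi-step Vizing algorithm of Bernshteyn and Dhawan~\cite{BD1}, which builds on~\cite{GrP,Ber,Chr}. The chains, the backtracking rule, and the idea of counting chains backward are due to those works. Our contribution is a second count, which runs forward in the \emph{new} coloring. Together, the two counts remove the factor $\log n$.
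\item \textbf{One-level splitting.} For amortized bounds, a single random partition with random evictions reduces the degree to $\widetilde O(\epsilon^{-2})$. The eviction rule follows the partial resampling idea of Harris and Srinivasan~\cite{HS}.
\item \textbf{Sparse leftovers.} We show that $\poly(\Delta)$ local rounds with $\Delta+1$ colors leave a set of uncolored edges that is as sparse as a random set. One extra color, used to cut alternating paths as in the work of Su and Vu~\cite{SV}, then completes the coloring within small components.
\end{enumerate}

\paragraph{Two comments on our guarantees.} \textbf{(A)} \Cref{thm:main} is amortized, so it does not subsume the theorem of~\cite{GP}. \Cref{thm:worst} keeps their kind of guarantee, but its dependence on $\epsilon$ is exponential in the new range. We do not obtain the natural common strengthening, namely $\Delta+1$ colors in $\poly(\Delta)$ worst-case expected time. \textbf{(B)} Our proofs are self-contained, except that the second sentence of \Cref{thm:worst} uses the theorem of~\cite{GP} quoted above when $\Delta\ge\Delta_\epsilon$.

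\subsection{Other Related Work}

\paragraph{Dynamic edge coloring.} Duan, He, and Zhang~\cite{DHZ} used randomly truncated alternating paths to get $(1+\epsilon)\Delta$ colors in polylogarithmic amortized time for large $\Delta$. Chang et al.~\cite{CHLPU} constructed partial $(\Delta+1)$ edge colorings of bounded-degree graphs in which coloring one more edge forces $\Omega(\log n)$ recolorings; see also~\cite{SK}. A bound independent of $n$ must therefore exploit how the current coloring was produced.

\paragraph{Dynamic entropy compression.} Assadi and Yazdanyar~\cite{AY} and Haeupler et al.~\cite{HMRST} applied entropy compression, which originates in the algorithmic Lov\'asz Local Lemma~\cite{MT}, across an entire update sequence. The former obtain $n$-independent amortized bounds for vertex coloring of triangle-free graphs against an oblivious adversary. We follow this general plan, phrased as a bound on the weight entering each state, in the spirit of~\cite{AIS}.

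\paragraph{Static and distributed edge coloring.} Bernshteyn and Dhawan~\cite{BD2} compute a $(1+\epsilon)\Delta$ edge coloring in linear time for fixed $\epsilon$ and all $\Delta\ge1/\epsilon$. \Cref{thm:main} is a dynamic counterpart of their result. Flipping many paths of one color pair in parallel, as we do in \Cref{sec:worst}, appears in the work of Karloff and Shmoys~\cite{KS} and in the distributed $(\Delta+2)$ edge-coloring algorithm of~\cite{SV}. Our component analysis is a shattering argument in the tradition of Beck~\cite{Beck}, with a union bound over dense connected sets as in~\cite{FGL}.

\section{Technical Overview}

\paragraph{$\Delta+1$ colors.} Vizing's proof colors a new edge by flipping a two-colored path and shifting colors in a fan. If the path is long, a multi-step chain cuts it at one of $\ell=\poly(\Delta)$ random positions and continues from the edge that was cut. A particular chain with $k$ cuts then has probability about $\ell^{-k}$. In the old coloring, only $\poly(\Delta)^k$ such chains end at a given vertex. The usual analysis sums over all $n$ vertices and obtains $k=O(\log n)$.

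We look at the new coloring instead. There, each flipped path \emph{stops} exactly where it was cut. Starting from the inserted edge, we can thus find all the cuts using $O(\log\Delta)$ bits of advice per cut, and undo the whole chain. The inserted edge needs no advice, because the adversary is oblivious. So each cut stores $\log\ell-O(\log\Delta)$ random bits in the coloring, while each update discards only $O(\log\Delta)$ bits. After $T$ updates, the coloring can hold $O(T\log\Delta)$ bits. This bounds the total number of cuts.

\paragraph{Large degrees.} Each edge joins a random subgraph. If that subgraph is full at an endpoint, a small random set of its edges there is evicted and placed again. Any prescribed sequence of evictions is unlikely, and summing over all sequences shows that $O(1)$ edges move per update.

\paragraph{Worst-case expected time.} The entropy argument allows a long history to pay for one expensive update. To exclude this, we maintain the output of a static algorithm with persistent randomness, as in~\cite{BCPS,GP}. Its first phase has radius $\poly(\Delta)$ and leaves any $k$ given edges uncolored with probability at most $(\Delta+1)^{-60k}$. Its second phase colors these edges one by one, cutting each path at the first edge that can take the extra color. Such a path stays next to leftover edges and edges of the extra color, so the second phase breaks into small components.

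\section{Fans, Flips, and Vizing Steps}\label{sec:steps}

We assume $\Delta\ge2$, as the case $\Delta=1$ is trivial, and put $q=\Delta+1$. We write $N[\cdot]$ for closed neighborhoods. We work in the word RAM model with lazily initialized memory.

A \emph{state} $\sigma=(\varphi,m)$ consists of a proper partial edge coloring $\varphi$ with colors in $[q]$ and, for each vertex $v$, a color $m(v)$ missing at $v$, called its \emph{spare}. Initially all spares equal $1$.

For colors $a\ne b$, the \emph{$(a,b)$-chain} of $v$ is its component in the subgraph of edges colored $a$ or $b$. If $v$ misses $a$ or $b$, this is a path starting at $v$, possibly with no edges. To \emph{flip} a chain is to exchange $a$ and $b$ on its edges and in the spares of its vertices. The result is a state, and flipping again restores the original. The spare of an interior vertex is outside $\{a,b\}$ and does not change.

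Let $xy$ be uncolored. Its \emph{fan} with \emph{pivot} $x$ is the sequence $z_0=y,z_1,\dots,z_r$ given by $\varphi(xz_{i+1})=m(z_i)$. It ends at the first $r$ such that either $m(z_r)$ is missing at $x$ (the fan is \emph{open}), or $m(z_r)=m(z_s)$ for some $s<r$ (the fan is \emph{closed}). Its vertices are distinct.

To \emph{rotate} an open fan, simultaneously set $\varphi(xz_i)\gets m(z_i)$ for $0\le i\le r$ and $m(z_i)\gets\varphi(xz_i)$ for $1\le i\le r$. Then reset $m(x)$ and $m(y)$ to the smallest colors missing there. This gives a state in which $xy$ is colored.

Suppose the fan is closed. Put $b=m(z_s)=m(z_r)$, and let $a$ be any color missing at $x$. A \emph{probe} is an initial segment of the $(a,b)$-chain of $z_s$ that avoids $x$, or an initial segment of the $(a,b)$-chain of $z_r$ that avoids both $x$ and $z_s$.

Given a stopping rule, we always find a probe as follows. Walk from $z_s$ until the rule applies or the chain ends. If this walk reaches $x$, walk from $z_r$ instead. In that case the chain of $z_s$ has ends $z_s$ and $x$, so it does not contain $z_r$, which misses $b$. Hence the second walk is a probe.

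\begin{lemma}[Vizing]\label{lem:step}
Let $Q$ be a probe starting at $u$. Suppose that $Q$ is a whole chain, or that we first uncolor one edge of $Q$. After we flip the chain of $u$, the fan of $xy$ is open and equals the part of the old fan up to $u$.
\end{lemma}
\begin{proof}
The flipped chain lies in $Q$, so no edge at $x$ changes. The spare of $u$ becomes $a$. No earlier fan vertex has spare $a$. The only one that can have spare $b$ is $z_s$, and then it is not on $Q$. So the earlier spares do not change.
\end{proof}

A \emph{step} consists of this optional uncoloring (the \emph{cut}), the flip, and the rotation. If the fan is already open, the step is just the rotation.

\section{Dynamic $(\Delta+1)$ edge coloring: $\poly(\Delta)$ amortized update time}

In this section, we prove \Cref{thm:vizing}. Set $\ell=256q^6$.

\subsection{The Algorithm}

We maintain a state in which every edge is colored. A deletion removes the edge and changes nothing else. Consider the insertion of $e=x_0y_0$, where $x_0$ has the smaller identifier. Let $\sigma=(\varphi,m)$ be the current state, with $e$ uncolored. The algorithm first searches for a sequence of steps without changing $\sigma$, and then performs them.

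\begin{definition}[Link]
A \emph{port} is a triple $(x,y,\beta)$ such that $xy$ has a color $\alpha\ne\beta$ and both $x$ and $y$ have an edge of color $\beta$. Its \emph{link} $\Lambda$ is computed in the state $\sigma-xy$ obtained by uncoloring $xy$. It consists of the port, the fan of $xy$ with pivot $x$, and, if the fan is closed with repeated spare $b$, the probe that stops after $\ell+2$ edges and uses
\[
a=\alpha\ \text{ if }b=\beta,\qquad a=m(x)\ \text{ otherwise}.
\]
The \emph{root link} is defined likewise from $e$ and $x_0$ in $\sigma$, with $a=m(x_0)$.
\end{definition}

Let $F(\Lambda)$ consist of the pivot and the fan vertices, and let $V(\Lambda)$ consist of $F(\Lambda)$ and the vertices of the probe. A link is \emph{long} if it has a probe $v_0v_1\cdots v_{\ell+2}$ with $\ell+2$ edges. Its $\ell$ \emph{children} are then the links of the ports $(v_{i+1},v_i,\varphi(v_{i-1}v_i))$ for $1\le i\le\ell$. Note that the pivot of a child is the endpoint \emph{farther} from $v_0$. All other links are \emph{terminal}. The probe of a terminal link, if any, is a whole chain of the state in which it was computed.

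\begin{observation}\label{obs:pairs}
For the link of a port, $\{a,b\}$ is equal to or disjoint from $\{\alpha,\beta\}$. The probe of any link is an initial segment of a chain of $\sigma$, starting at an end of that chain.
\end{observation}
\begin{proof}
We have $m(x)\notin\{\alpha,\beta\}$, and $b\ne\alpha$ because $x$ misses $\alpha$ in $\sigma-xy$. The edges of a probe have the same colors in $\sigma$, and its first vertex has spare $b$.
\end{proof}

Consider a sequence $\Lambda_0,\dots,\Lambda_k$ in which $\Lambda_0$ is the root link and every other link is a child of its predecessor. For $i<j$, we say that $\Lambda_j$ \emph{conflicts} with $\Lambda_i$ if $V(\Lambda_j)$ meets $F(\Lambda_i)$, or if $i\le j-2$ and $V(\Lambda_j)$ meets $V(\Lambda_i)$. A \emph{stack} is such a sequence with no conflicts. It is \emph{complete} if its last link is terminal.

\paragraph{Algorithm Description.} Start with the stack $(\Lambda_0)$.
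\begin{enumerate}
\item While the stack is not complete, \emph{draw} a uniformly random child of its last link and append it. If the new link has a conflict, take the smallest $i$ such that it conflicts with $\Lambda_i$, and remove all links after $\Lambda_i$.
\item Let $(\Lambda_0,\dots,\Lambda_k)$ be the complete stack, and let $x_jy_j$ be the edge of $\Lambda_j$, with pivot $x_j$. For $j=0,\dots,k$, perform the step given by the fan and probe of $\Lambda_j$. If $j<k$, this step cuts $x_{j+1}y_{j+1}$.
\end{enumerate}

\subsection{Correctness and Traceability}

Fix a complete stack. Write $Q_j$ for the probe of $\Lambda_j$, $(a_j,b_j)$ for its colors, and $u_j$ for its first vertex. For $j<k$, let $P_j$ be the part of $Q_j$ from $u_j$ to $y_{j+1}$. It has at least one edge.

\begin{lemma}\label{lem:trace}
All steps are valid, and they produce a state $\sigma'$ in which every edge is colored. For each $j<k$, the maximal $(a_j,b_j)$-alternating walk in $\sigma'$ that leaves $u_j$ along color $b_j$ ends at $y_{j+1}$.
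\end{lemma}
\begin{proof}
We show by induction that step $j$ is valid and that, for $j<k$, it changes only the spares in $F(\Lambda_j)$, the edges within $F(\Lambda_j)$, the edges of $P_j$, and the edge $x_{j+1}y_{j+1}$. For $j=0$, this follows from \Cref{lem:step}.

Let $j\ge1$. Since there are no conflicts, the following holds just before step $j$. At every vertex of $V(\Lambda_j)$, the spare and the incident colors are as in $\sigma-x_jy_j$, except that the two colors of $P_{j-1}$ have been exchanged. As $x_j\notin P_{j-1}$, the colors at $x_j$ and the fan are as in $\sigma-x_jy_j$. If $\Lambda_j$ has a probe, we claim that
\begin{equation}\label{eq:apart}
\text{$Q_j$ and $P_{j-1}$ have disjoint color pairs or are vertex-disjoint.}
\end{equation}
By Observation~\ref{obs:pairs}, we may assume that the pairs are equal. In $\sigma-x_jy_j$, the path $P_{j-1}$ is a whole chain, and $u_{j-1}$ is its only vertex whose spare is in the pair. The spare of $u_j$ is in the pair, and $u_j\ne u_{j-1}$ since there is no conflict. So $Q_j$ lies in another chain, which proves~\eqref{eq:apart}.

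Thus $Q_j$ is still a probe, and it is still a whole chain if $\Lambda_j$ is terminal. \Cref{lem:step} applies. For $j<k$, the flipped chain is $P_j$, and the flip changes no spare other than that of $u_j$. This completes the induction.

Now fix $j<k$. The rotation in step $j$ changes no edge of $P_j$, since $x_j\notin Q_j$. It changes no edge at $y_{j+1}$, since $y_{j+1}\notin F(\Lambda_j)$. So after step $j$, the path $P_j$ is colored $b_j,a_j,b_j,\dots$, and $y_{j+1}$ has no other edge with these colors. Its spare is outside $\{a_j,b_j\}$.

By~\eqref{eq:apart}, the cut and flip of step $j+1$ preserve these three facts. The rotation of that step recolors only edges at $x_{j+1}\notin P_j$, and it gives $x_{j+1}y_{j+1}$ the spare of $y_{j+1}$. So the walk still ends at $y_{j+1}$. Later steps do not touch $V(\Lambda_j)$.
\end{proof}

\begin{lemma}[Forward count]\label{lem:forward}
Fix the graph, the edge $e$, a state $\sigma'$, and $k\ge0$. At most $q^{5(k+1)}$ pairs of a state $\sigma$ and a complete stack $(\Lambda_0,\dots,\Lambda_k)$ for $\sigma$ produce $\sigma'$.
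\end{lemma}
\begin{proof}
For each $j$, record five numbers in $[q]$: the position of $x_j$ among the neighbors of $y_j$, the position of $u_j$ among the neighbors of $x_j$, the colors $a_j$ and $b_j$, and the spare of $x_j$ before step $j$. If the last fan is open, let $u_k$ be its last vertex, and signal this by $a_k=b_k=1$. We show that the record and $\sigma'$ determine the pair.

We know $y_0$. Given $y_j$, the record gives $x_j$ and $u_j$, and \Cref{lem:trace} gives $y_{j+1}$. So we find all these vertices.

Next, we undo the steps in the order $j=k,\dots,0$. Let $z_0=y_j,\dots,z_t=u_j$ be the fan rotated in step $j$. After the rotation, the spare of $z_i$ equals the color of $x_jz_{i-1}$ for $i\ge1$. We can therefore follow the fan backward from $u_j$ to $y_j$. To undo the rotation, exchange the spare of $z_i$ with the color of $x_jz_i$ for each $i\ge1$. Then make the color of $x_jy_j$ the spare of $y_j$, uncolor this edge, and restore the recorded spare of $x_j$.

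If $a_j\ne b_j$, undo the flip by flipping the $(a_j,b_j)$-chain of $u_j$. If $j<k$, undo the cut by giving $x_{j+1}y_{j+1}$ the unique color of $\{a_j,b_j\}$ missing at $x_{j+1}$. In the end we obtain $\sigma$. Together with the edges $x_jy_j$, it determines the stack.
\end{proof}

\subsection{Implementation Details and Analysis}

We first analyze the search for a fixed state $\sigma$.

\begin{lemma}[Backward count]\label{lem:backward}
Let $\Lambda$ be the last link of a stack. Let $n_i$ count the continuations $\Lambda'_1,\dots,\Lambda'_i$, each link a child of the one before, in which $\Lambda'_i$ conflicts with $\Lambda$. Then $n_1\le q^6$, and $n_i\le2\ell q^{3i}$ for $i\ge2$.
\end{lemma}
\begin{proof}
We count only non-root links. Each vertex is the pivot of at most $\Delta^2$ of them.

Fix a vertex $w$. If $w\in F(\Lambda')$, the pivot of $\Lambda'$ is in $N[w]$. If $w$ is on the probe of $\Lambda'$, then by Observation~\ref{obs:pairs} the pivot is adjacent to an end of one of the $\binom q2$ chains of $\sigma$ through $w$. So $w\in V(\Lambda')$ for at most $(q+q\Delta^2)\Delta^2\le q^5$ links $\Lambda'$. As $|F(\Lambda)|\le q$, we get $n_1\le q^6$.

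Next, fix a link with port $(x,y,\beta)$. The probes of all its parents start at the same vertex, found by following the $(\varphi(xy),\beta)$-chain of $\sigma$ from $y$ away from $x$. So its parents have at most $\Delta$ possible pivots. Hence it has at most $q^3$ parents. At most $q$ of these are children of $\Lambda$, because the children of $\Lambda$ have distinct pivots. For $i\ge2$, choosing $\Lambda'_i,\dots,\Lambda'_1$ in this order gives
\[
n_i\le|V(\Lambda)|\cdot q^5\cdot q^{3(i-2)}\cdot q\le2\ell q^{3i}.\qedhere
\]
\end{proof}

Give a sequence of $t$ draws the \emph{weight} $(2/\ell)^t$, which is $2^t$ times its probability.

\begin{lemma}\label{lem:weight}
The sequences of draws that lead from $(\Lambda_0)$ to a given stack $(\Lambda_0,\dots,\Lambda_k)$ have total weight at most $2(4/\ell)^k$. In particular, the search terminates with probability one.
\end{lemma}
\begin{proof}
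A \emph{loop} at a stack $S$ is a possibly empty sequence of draws that leads from $S$ to $S$ and never removes a link of $S$. We show by induction on $t$ that, for every $S$, the loops with at most $t$ draws have total weight at most $2$. This is clear for $t=0$.

A nonempty loop consists of a first return to $S$ followed by a shorter loop. Let $\Lambda'_i$ be the last draw of the first return, and let $\Lambda'_1,\dots,\Lambda'_{i-1}$ be the links above $S$ at that moment. Then $\Lambda'_i$ conflicts with the last link of $S$. The first return consists of the $i$ draws of these links, separated by $i-1$ shorter loops at the intermediate stacks. By induction and \Cref{lem:backward}, first returns have total weight at most
\[
\sum_{i\ge1}n_i(4/\ell)^i\le\frac{4q^6}{\ell}+2\ell\sum_{i\ge2}\Bigl(\frac{4q^3}{\ell}\Bigr)^i\le\frac{68q^6}{\ell}\le\frac12.
\]
So the loops have total weight at most $1+\frac12\cdot2=2$.

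A sequence leading to $(\Lambda_0,\dots,\Lambda_k)$ splits in the same way into $k$ prescribed draws and $k+1$ loops. This gives the bound $2^{k+1}(2/\ell)^k$. There are finitely many stacks, since nonconsecutive links are vertex-disjoint. Hence the number $\tau$ of draws satisfies $\sum_t2^t\Pr[\tau\ge t]<\infty$.
\end{proof}

\begin{proof}[Proof of \Cref{thm:vizing}]
The coloring is proper by \Cref{lem:trace}. Fix the update sequence. Let $\tau_t$ be the number of draws in update $t$, and let $\sigma_t$ be the state after it. Define
\[
f_t(\sigma')=\E\bigl[2^{\tau_1+\dots+\tau_t}\cdot\mathbf 1\{\sigma_t=\sigma'\}\bigr].
\]
Then $f_t(\sigma')=\sum_\sigma f_{t-1}(\sigma)W_t(\sigma,\sigma')$, where $W_t(\sigma,\sigma')$ is the total weight of the executions of update $t$ that turn $\sigma$ into $\sigma'$. For an insertion, Lemmas~\ref{lem:forward} and~\ref{lem:weight} give
\[
\sum_\sigma W_t(\sigma,\sigma')\le\sum_{k\ge0}q^{5(k+1)}\cdot2(4/\ell)^k\le4q^5.
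\]
For a deletion, this sum is at most $q$, as only the color of the deleted edge is lost. By induction, $f_T(\sigma')\le(4q^5)^T$ for every $\sigma'$.

The final graph has at most $T$ edges, and only the at most $2T$ vertices that ever had an edge can have changed their spares. So there are at most $q^{3T}$ possible final states, and
\[
\E\bigl[2^{\tau_1+\dots+\tau_T}\bigr]\le(4q^8)^T.
\]
By Markov's inequality, there are at most $T\log_2(4q^8)+s$ draws with probability at least $1-2^{-s}$.

Each vertex stores its edges in an array indexed by color, together with the at most two links of the stack that contain it. Computing, testing, removing, or executing a link then takes $O(\ell)=O(\Delta^6)$ time. We compute one link per insertion and one per draw, which gives the stated bound.
\end{proof}

\section{Dynamic $(1+\epsilon)\Delta$ edge coloring: $\poly(1/\epsilon)$ amortized update time}

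In this section, we reduce the degree to $\widetilde O(\epsilon^{-2})$ and prove \Cref{thm:main}.

\begin{lemma}\label{lem:split}
Let $\theta>0$ and let $H\ge1$ be an integer. Put $\mu=\Delta/H$, $s=\lceil\theta\mu\rceil$, and $D=\lceil\mu\rceil+2s$, and suppose that $(1+\theta)^s\ge16s$. Then we can maintain a partition of the edges into $H$ subgraphs of maximum degree at most $D$. For every fixed sequence of $T$ updates, the expected time and the expected number of updates to the subgraphs are $O(T)$.
\end{lemma}
\begin{proof}
A deleted edge just leaves its subgraph. An inserted edge enters a queue. While the queue is nonempty, we remove its first edge $e$ and \emph{place} it as follows. Choose a uniformly random class $c\in[H]$. At each endpoint of $e$ that already has $D$ other edges of class $c$, \emph{evict} a uniformly random set of $s$ of them, and append them to the queue in lexicographic order. Then add $e$ to subgraph $c$.

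The degree bound always holds. With one array per vertex and class, an eviction takes $O(s)$ time. So it suffices to show that the number $K$ of evictions has expectation $O(T/s)$.

Stop the run after $t$ placements if it has not ended earlier. Its \emph{log} lists the set evicted, if any, at each endpoint in each placement. Fix a log, and put $w=H^{-s}/\binom Ds$. At each moment, the log determines the number $j$ of evictions so far and the set $P$ of edges that have a class, counting an edge as soon as it has chosen one. We claim that, for every $\chi:P\to[H]$,
\[
\Pr[\text{the run has followed the log and the classes are }\chi]\le H^{-|P|}w^j.
\]
This follows by induction over three kinds of events.
\begin{itemize}
\item When $e$ chooses a class, $\chi$ determines the previous classes and the choice. The choice has probability $1/H$, and $|P|$ grows by one.
\item At an eviction, $\chi$ determines the previous classes, because the evicted edges had the class of $e$. The logged set is chosen with probability $1/\binom Ds$, and $|P|$ drops by $s$.
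\item At a deletion, there are $H$ possible previous assignments, and $|P|$ drops by one.
\end{itemize}
Summing over $\chi$, a log with $j$ evictions has probability at most $w^j$.

Represent a log by a forest with one tree per insertion. The children of a placement are the next placements of the edges it evicts, grouped by endpoint. Placements that have not happened yet are leaves. For fixed $t$, the forest determines the log. Give each eviction weight $2w$. An eviction has at most $\binom\Delta s$ possible sets, and
\[
\binom\Delta sw\le\Bigl(\frac{\mu}{D-s}\Bigr)^s\le(1+\theta)^{-s}\le\frac1{16s}.
\]
Let $g_h$ be the largest total weight of the trees of height at most $h$ with a given root. Then $g_0=1$ and $g_{h+1}\le(1+g_h^s/(8s))^2$. Since $(1+1/s)^s<3$, induction gives $g_h\le1+1/s$. Letting $t\to\infty$, we obtain $\E[2^K]\le(1+1/s)^T$. Jensen's inequality gives $\E[K]=O(T/s)$.
\end{proof}

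\begin{proof}[Proof of \Cref{thm:main}]
Put $\mu_0=C\epsilon^{-2}\log(2/\epsilon)$ for a large constant $C$. If $\Delta<\mu_0$, use \Cref{thm:vizing}, noting that $\Delta+1\le(1+\epsilon)\Delta$.

Otherwise, take $\theta=\epsilon/4$ and $H=\lfloor\Delta/\mu_0\rfloor$. Then $\mu\in[\mu_0,2\mu_0]$ and $(1+\theta)^s\ge\exp(\theta^2\mu_0/2)\ge16s$, so \Cref{lem:split} applies. Run \Cref{thm:vizing} on each subgraph with its own palette. The number of colors is
\[
H(D+1)\le H\bigl((1+2\theta)\mu+4\bigr)\le(1+\epsilon)\Delta.
\]
The partition never looks at the colors. Conditional on its randomness, each subgraph therefore receives a fixed update sequence. The total expected time is $O(TD^6\log D)$, and $D=O(\mu_0)$.
\end{proof}

\section{Dynamic $(\Delta+2)$ edge coloring: $2^{\poly(\Delta)}$ worst-case expected update time}\label{sec:worst}

In this section, we prove \Cref{thm:worst}, apart from a component bound that we defer to \Cref{sec:components}. States still use $q=\Delta+1$ colors. The pivot of an uncolored edge is its endpoint with the smaller identifier. The \emph{data} of a vertex consists of its spare and its incident edges, with their colors and status.

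\subsection{The Static Algorithm}

\paragraph{First phase.} Initially, all edges are uncolored and \emph{waiting}. The phase uses two parameters $J,L=\poly(\Delta)$, fixed in \Cref{lem:sparse}. It consists of $J$ \emph{sweeps}. Each sweep has one round for each $(a,b)\in[q]^2$, in lexicographic order. Round $(a,b)$ works as follows.
\begin{enumerate}
\item A waiting edge with pivot $x$ is \emph{ready} if $m(x)=a$ and the last vertex of its fan has spare $b$.
\item Each ready edge plans a step. If its fan is closed, it finds the $(a,b)$-probe $v_0v_1\cdots$ that stops after $2L+3$ edges. If the probe has fewer edges, it is a whole chain and is flipped in full. Otherwise, the step cuts $v_iv_{i+1}$ for a uniformly random $i\in[L]$.
\item The \emph{footprint} of a ready edge is $N[x]$, together with the last vertex of the probe if the probe is flipped in full.
\item Each ready edge becomes \emph{active} independently with probability $p=1/(100\kappa^2q^2)$, where $\kappa=4q^3$. An active edge \emph{wins} if its footprint meets that of no other active edge.
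\item The winners perform all their cuts and flips, and then all their rotations. The edges that are cut are \emph{dropped}: they stay uncolored and are not waiting.
\end{enumerate}

Call the \emph{used part} of a probe the whole probe if it is flipped in full, and $v_0\cdots v_{L+1}$ otherwise. Every vertex of the used part outside the footprint has edges of both colors $a$ and $b$. This gives the following.

\begin{observation}\label{obs:footprint}
Outside its footprint, a step of round $(a,b)$ changes no spare, and it changes no edge at a vertex that misses $a$.
\end{observation}

The steps of the winners are compatible. Indeed, two of their probes can lie in the same chain only if they start at opposite ends. As the footprints are disjoint, this chain has at least $2L+3$ edges. Hence all used parts are vertex-disjoint. By Observation~\ref{obs:footprint}, no winner changes the edges at another winner's pivot or the spares in its fan. So \Cref{lem:step} applies to each winner, and the rotations act on disjoint vertex sets.

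In each round, the new data of a vertex depends only on the data and random choices within distance $O(L)$. So its data after the first phase depends only on the graph and the random choices within some distance $\rho=O(Jq^2L)=\poly(\Delta)$. Let $X$ be the set of edges that are waiting or dropped at the end.

\paragraph{Second phase.} Start with an empty matching $M$, and call an edge \emph{free} if it shares no endpoint with $M$. Process the edges of $X$ in lexicographic order. For each, perform a step with $a=m(x)$, where the walk stops after its first free edge. If the probe ends with a free edge, cut that edge and add it to $M$. Otherwise the probe is a whole chain. By \Cref{lem:step}, all edges outside $M$ are eventually colored. Give the matching $M$ the color $\Delta+2$.

Let $Z$ be the set of endpoints of the edges in $X$ and in the final $M$, and put $U=N[Z]$. For $e\in X$ with pivot $x$, let $Y_e$ consist of $N[x]$ and the vertices on the one or two walks of its step.

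\begin{observation}\label{obs:region}
The step of $e$ reads and writes data only in $Y_e$. The set $Y_e$ is connected and contained in $U$.
\end{observation}
\begin{proof}
Only the containment needs an argument. A traversed edge that is not free has an endpoint in $M$. A traversed free edge either joins $M$ or ends an abandoned walk at $x$. So every traversed edge has an endpoint in $Z$.
\end{proof}

\subsection{The Dynamic Algorithm}

When an edge is inserted, we sample its activation coin and cut position for every round, and we keep them while the edge exists. We maintain the data of every vertex after each of the two phases.

Fix an update, and use the superscripts $\old$ and $\new$ for the static executions before and after it. Let $G^\cup$ be the larger of the two graphs. Let $B$ be the set of vertices within distance $\rho+1$ of the updated edge in $G^\cup$. The first-phase data can change only in $B$. We recompute it there by simulating the first phase on a ball of radius $O(\rho)$, in time $2^{\poly(\Delta)}$.

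To repair the second phase, call the components of $G^\old[U^\old]$ the \emph{old components}. They can be explored using the stored data. Let $A$ be the union of $B$ and all old components that meet $B$. Repeat the following \emph{trial}.
\begin{enumerate}
\item Copy the new first-phase data of $A$. On this copy, run the second phase for the edges of $X^\new$ whose pivot is in $A$.
\item If a step tries to access a vertex $w\notin A$, abort the trial. Add $w$ and its old component, if any, to $A$, and start again.
\item If the trial finishes, store its result as the final data of $A$ and stop.
\end{enumerate}

\begin{lemma}\label{lem:repair}
The repair produces the output of the static algorithm on the new graph. Throughout, $A$ lies in the component of $G^\cup[B\cup U^\old\cup U^\new]$ that contains $B$.
\end{lemma}
\begin{proof}
Fix a trial. Call a step \emph{inner} if its pivot is in $A$, and \emph{outer} otherwise. The set $A$ contains every old component that it meets. By Observation~\ref{obs:region}, in the old execution the inner steps stay inside $A$ and the outer steps stay outside. Since $B\subseteq A$, both executions have outer steps for the same edges and start with the same data outside $A$.

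Now follow the new static execution up to the first time an inner step accesses a vertex outside $A$. By induction along the lexicographic order, its data outside $A$ agrees with the old execution, and its data inside $A$ agrees with the trial. So if the trial finishes, the stored result is correct. If it aborts at $w$, the new execution also accesses $w$, and thus $w\in U^\new$. Moreover, $w$ has a neighbor in $A$, because a step explores outward from its pivot. This proves the second claim.
\end{proof}

Let $K(v)$ be the vertex set of the component of $v$ in $G^\cup[U^\old\cup U^\new]$. It is empty if $v\notin U^\old\cup U^\new$.

\begin{lemma}\label{lem:component}
For every vertex $v$ and every constant $c\ge1$, we have $\E[|K(v)|^c]=O(q^c)$.
\end{lemma}

\begin{proof}[Proof of \Cref{thm:worst}]
Correctness follows from \Cref{lem:repair}. Consider the final set $A$. There are at most $|A|$ trials, so the repair takes $O((q|A|)^c)$ time for an absolute constant $c$. By \Cref{lem:repair},
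\[
|A|\le\sum_{v\in N[B]}\bigl(1+|K(v)|\bigr).
\]
The set $N[B]$ does not depend on the random choices, and it has size $2^{\poly(\Delta)}$. Convexity and \Cref{lem:component} give $\E[|A|^c]=|N[B]|^c\cdot O(q^c)=2^{\poly(\Delta)}$.

For the second statement, use~\cite[Theorem~1]{GP} if $\Delta\ge\Delta_\epsilon$. If $2/\epsilon\le\Delta<\Delta_\epsilon$, use the algorithm above. Then $\Delta+2\le(1+\epsilon)\Delta$ and $\Delta=\widetilde O(\epsilon^{-2})$.
\end{proof}

\section{Proof of the Component Bound}\label{sec:components}

\subsection{Sparsity of the Leftover Edges}

\begin{lemma}\label{lem:sparse}
There are $J,L=\poly(\Delta)$ such that, in every graph of maximum degree at most $\Delta$, every edge set $S$ satisfies $\Pr[S\subseteq X]\le q^{-60|S|}$.
\end{lemma}
\begin{proof}
Put $\eta=q^{-120}/16$ and $\gamma=p/(4q^2\kappa^2)$. Set $J=2\lceil\ln(2/\eta)/\gamma\rceil$ and $L=\lceil Jq^2/\eta\rceil$. We show that a nonempty set $S$ ends up entirely dropped with probability at most $\eta^{|S|}$, and entirely waiting with probability at most $\eta^{|S|}$. This suffices. If $S\subseteq X$, at least half of its edges are of one kind, so
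\[
\Pr[S\subseteq X]\le2\cdot2^{|S|}\eta^{|S|/2}\le q^{-60|S|}.
\]

\emph{Dropped edges.} In a round, condition on the past and on the activation coins. This fixes the winners. Their cuts are chosen independently and uniformly from disjoint sets of $L$ edges. So any $j$ given edges are all dropped in this round with probability at most $L^{-j}$. Summing over the assignments of the edges of $S$ to the $Jq^2$ rounds gives $(Jq^2/L)^{|S|}\le\eta^{|S|}$.

\emph{Waiting edges.} In each round, a vertex $w$ lies in at most $2q^2$ footprints, since the pivot is in $N[w]$ or is adjacent to the other end of the chain of $w$. A footprint has at most $2q$ vertices. Hence every footprint, and every set $N[x]$, meets at most $\kappa$ footprints. Say that a ready edge \emph{threatens} a waiting edge with pivot $x$ if its footprint meets $N[x]$. In a round, each edge threatens at most $\kappa$ edges and is threatened by at most $\kappa$ edges.

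Suppose that no active edge threatens a waiting edge $e$ during a sweep. By Observation~\ref{obs:footprint}, the spares in $N[x]$ stay fixed. Put $a=m(x)$. By the same observation, the edges at $x$ do not change during the consecutive rounds $(a,1),\dots,(a,q)$. So the fan of $e$ is the same in all these rounds, and $e$ is ready in one of them.

During a sweep, at most $\kappa q^2|S|$ coins are tossed by edges that threaten an edge of $S$. Whether a coin counts is known before it is tossed. Put $h=\lceil|S|/(2\kappa)\rceil$, and call the sweep \emph{noisy} if at least $h$ of these coins activate their edges. Conditional on the past, this has probability at most
\[
\binom{\kappa q^2|S|}{h}p^h\le(6\kappa^2q^2p)^h\le16^{-h}.
\]
Suppose that a sweep is not noisy and all of $S$ keeps waiting. Then fewer than $|S|/2$ edges of $S$ are threatened by active edges. So the sweep contains a \emph{rich} round, meaning one in which at least $|S|/(2q^2)$ edges of $S$ are ready.

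Consider a rich round. For a ready edge $e$, let $C_e$ be the set of ready edges whose footprints meet that of $e$. Then $|C_e|\le\kappa$, and $e$ wins if it is the only active edge of $C_e$. This has probability at least $p(1-p)^\kappa\ge p/2$. Each $C_e$ meets at most $\kappa^2$ sets $C_{e'}$, including itself. So we can greedily select at least $|S|/(2q^2\kappa^2)$ ready edges of $S$ with disjoint sets $C_e$, and these win independently. Conditional on the past, no edge of $S$ wins with probability at most $\exp(-\gamma|S|)$.

If all of $S$ is waiting at the end, then either $J/2$ sweeps are noisy, or $J/2$ rich rounds occur and none of the first $J/2$ has a winner in $S$. The probability is at most
\[
2^J\,16^{-hJ/2}+\exp(-\gamma|S|J/2)\le2\exp(-\gamma|S|J/2)\le\eta^{|S|}.\qedhere
\]
\end{proof}

\subsection{Counting Connected Sets}

\begin{proof}[Proof of \Cref{lem:component}]
Suppose that $K=K(v)$ is nonempty. Let $k$ be the number of edges of $X^\old$ inside $K$ plus the number of edges of $X^\new$ inside $K$. Put $Z_K=K\cap(Z^\old\cup Z^\new)$.

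In either execution, an edge of $X$ or $M$ with one endpoint in $K$ lies inside $K$. By Observation~\ref{obs:region}, each edge of $M$ inside $K$ was created by an edge of $X$ inside $K$, and each step creates at most one. So $|Z_K|\le4k$. Every vertex of $K$ is in $N[Z_K]$. Hence $k\ge1$ and $|K|\le4kq$.

Join two vertices of $Z_K$ if their distance within $K$ is at most three. Since $K$ is connected and $K\subseteq N[Z_K]$, the resulting graph is connected. Take a spanning tree of it, replace its edges by these short paths, and add $v$. This gives a connected set of at most $12k$ vertices that contains $v$ and $Z_K$. It spans at least $\lceil k/2\rceil$ edges of $X^\old$ or at least $\lceil k/2\rceil$ edges of $X^\new$.

There are at most $q^{24k}$ connected sets of at most $12k$ vertices containing $v$, since each is traced by a walk of $24k$ steps that is allowed to stand still. Each spans at most $6kq$ edges, so it has at most $\binom{6kq}{\lceil k/2\rceil}\le(33q)^k$ edge subsets of size $\lceil k/2\rceil$.

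The adversary is oblivious, so \Cref{lem:sparse} applies to each of the two executions separately. As $q\ge3$, a given value of $k$ has probability at most
\[
2\cdot q^{24k}\cdot(33q)^k\cdot q^{-30k}\le2\cdot2^{-k}.
\]
Therefore $\E[|K(v)|^c]\le\sum_{k\ge1}(4kq)^c\,2^{1-k}=O(q^c)$.
\end{proof}

\end{document}
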